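\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fe}{\mathfrak e}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\vir}{\mathrm{vir}}

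\begin{document}
\title[Zero-cycles on covers of surfaces]
{Zero-cycles on covers of surfaces.\\ Bloch's conjecture from wall-crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The generalized Bloch conjecture predicts that a dominant rational map of
complex projective surfaces which is an isomorphism on holomorphic forms is
an isomorphism on rational Chow groups of zero-cycles. For surfaces with
$p_g>0$ we prove this for all maps of degree at most four, for maps of any
degree between surfaces of general type with $\chi(\cO)\ge31$, and for
quotients by arbitrary finite groups when $\chi(\cO)\ge54$. The proof rests
on a wall-crossing formula, with values in Chow groups, for pairs of sheaves
on the two surfaces joined by a homomorphism.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\pi\colon S\dashrightarrow Y$ be a dominant rational map of smooth
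complex projective surfaces, and suppose that every holomorphic form on $S$
comes from $Y$. Bloch's conjecture on the action of correspondences
\cite{Bl} predicts that
$\pi_*\colon\CH_0(S)_\Q\to\CH_0(Y)_\Q$ is an isomorphism.

For $p_g=0$ this follows from the vanishing of the Albanese kernel. That is
due to Bloch--Kas--Lieberman \cite{BKL} for surfaces not of general type,
and a proof for all surfaces is given in the recent preprint \cite{OAI}. We
consider the complementary case
\begin{equation}\label{eq:star}
 p_g(S)=p_g(Y)>0,\qquad q(S)=q(Y),\tag{$*$}
\end{equation}
where both Chow groups are infinite dimensional. Here the prediction has been
verified for special surfaces. Examples are symplectic automorphisms of $K3$
surfaces (Voisin \cite{Vo}, Huybrechts \cite{Hu}; see also \cite{CL}), of most
elliptic surfaces and most genus two fibrations (Du--Liu \cite{DL1,DL2}), and
certain Todorov surfaces (Laterveer \cite{La}).

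Our main result (Theorem~\ref{thm:main}) establishes the prediction whenever
$\deg\pi\le4$. The map need not be Galois, and the surfaces are arbitrary.
The theorem also covers every degree if $Y$ is of general type with
$\chi(\cO_Y)\ge31$, and every finite group quotient if $\chi(\cO_Y)\ge54$.
Thus, for maps between minimal surfaces of general type, the conjecture holds
outside finitely many families of surfaces. We do not settle the remaining
maps of degree at least five.

The essential cases are $n=\deg\pi=2,3$. We study triples consisting of a
rank $2$ sheaf $E$ on $S$, a rank $n$ sheaf $F$ on $Y$, and a map
$\pi_*E\to F$. Our second result (Theorem~\ref{thm:wall}) is a wall-crossing
formula for them. When $p_g>0$, formulas of this kind usually involve only
finitely many divisor classes. In ours only the \emph{norm} of a line bundle
on $S$ is constrained, so the formula contains a sum over the whole lattice
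$\Ker\pi_*$. If the conjecture failed, the formula would stay true with the
self-intersection of a test class replaced by an independent variable. We
rule this out by computing a coefficient of a universal series.

The idea of leaving copies of the surface unintegrated in a virtual
localization formula, so that a relation between the diagonal and a lattice
sum appears, comes from \cite{OAI}. So does the use of a sum of squares to
exclude cancellation. The wall-crossing uses Mochizuki's enhanced master
spaces \cite{Mo}, in the form given for quivers by Nakajima--Yoshioka
\cite[\S\S5,6]{NY}. The exponential shape of wall-crossing terms goes back to
\cite{EGL,GNY}.

Section~\ref{sec:main} contains the statements. In \S\ref{sec:app} we deduce
the cases of higher degree from $n=2,3$. In \S\ref{sec:part} we treat
$n=2,3$, assuming the wall-crossing formula, which is then proved in
\S\S\ref{sec:quiver},~\ref{sec:wall}.

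\section{Main result}\label{sec:main}

\subsection*{Notations}
Surfaces are smooth and projective over $\C$, and connected unless we say
otherwise. Chow groups have rational coefficients. We write $X^{[m]}$ for the
Hilbert scheme of points, and $\RHom$, $R\Gamma$ also for their versions in
families. For a $K$-class $V$ and a variable $w$ put
$e_w(V)=\sum_ic_i(V)w^{\rk V-i}$. For a class on $M\times S^k$, the symbol
$\int_M$ means push-forward to $S^k$. The coefficient of $u^{-1}$ is denoted
by $\Res_u$.

We use two general facts about virtual classes. On a quasi-projective scheme
the class depends only on the $K$-class of the obstruction theory \cite{Si}.
It vanishes if the obstruction sheaf has a surjective cosection \cite{KL}.

\subsection{Zero-cycles}

\begin{Theorem}\label{thm:main}
Let $\pi\colon S\dashrightarrow Y$ be a dominant rational map satisfying
\eqref{eq:star}. Then $\pi_*\colon\CH_0(S)\to\CH_0(Y)$ is an isomorphism in
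each of the following cases:
\begin{enumerate}
\item $\deg\pi\le4$;
\item $Y$ is of general type and $\chi(\cO_Y)\ge31$;
\item $\pi$ is birational to the quotient by a finite group and
$\chi(\cO_Y)\ge54$.
\end{enumerate}
\end{Theorem}

Albanese kernels are uniquely divisible by Roitman's theorem, so $\pi_*$
then identifies them integrally.

\subsection{The projector}\label{subsec:proj}
Let $n=\deg\pi\in\{2,3\}$. The problem is birational, and we may assume that
$\pi$ is finite. Indeed, give the branch curve normal crossings. The two local
monodromies at a crossing commute in $\mathfrak S_n$, so they generate the
same cyclic group. Blowing up the crossing creates a curve whose monodromy is
their product. After two rounds of blow-ups the branch curve is smooth, and
then so is the normalization of $Y$ in $\C(S)$.

Fix $0\ne\eta\in H^0(K_Y)$. Blow up three general points of $Y$ and their
preimages. Let $e_0,e_1,e_2\subset Y$ be the exceptional curves. Each is a
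reduced connected component of $C=\operatorname{div}\eta$. Choose two curves
$e_i',e_i''\subset S$ over $e_i$, and put
\[
 v_i=e_i'-e_i'',\qquad \Lambda=\Q v_1\oplus\Q v_2 .
\]

By \eqref{eq:star} and the Lefschetz $(1,1)$-theorem, the kernel of $\pi_*$ on
$\CH^1(S)$ maps isomorphically to the kernel of $\pi_*$ on $H^*(S,\Q)$. It is
negative definite. Take dual bases $\{\xi_i\},\{\xi^i\}$ of it, and set
\[
 \varpi=\Delta_S-\tfrac1n[S\times_YS],\qquad
 p=\varpi-\sum_i\xi_i\times\xi^i\quad\in\CH^2(S\times S).
\]
Then $p$ is a symmetric idempotent with $p\varpi=p$. It is homologically
trivial and kills $\CH^1(S)$.

\begin{Theorem}\label{thm:p}
We have $p=0$.
\end{Theorem}

Products of divisors act trivially on zero-cycles. Hence $\pi^*\pi_*=n$ on
$\CH_0(S)$, which is Theorem~\ref{thm:main} in degrees $2$ and $3$.

\subsection{Moduli spaces}\label{subsec:moduli}
In the rest of this section we also allow $n=1$, that is, $S=Y$. Let
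$\omega=K_S-\pi^*K_Y$ and $\pi^!F=\pi^*F(\omega)$. Fix an ample divisor $H$ on
$Y$, with slope $\mu$. For a sheaf $E$ on $S$ put $\mu(E)=\mu(\pi_*E)$.

We consider torsion free sheaves $E$ of rank $2$ on $S$ and $F$ of rank $n$ on
$Y$, with given determinants $d_E,d_F$ and given $c_2(E),c_2(F)$. We assume:
\begin{itemize}
\item[(A1)] $d_E\cdot\pi^*H$ is odd, and $d_F\cdot H$ is prime to $n$.
\item[(A2)] $g:=\mu(F)-\mu(E)>c_0$.
\item[(A3)] If $n\ge2$, then $|d_E\cdot v_0|>c_0$, and
$2d_F+2\pi_*\omega-\pi_*d_E$ is not pseudo-effective.
\end{itemize}
Here $c_0$ is a large constant depending only on $\pi$ and $H$. There is no
condition on the second Chern classes.

Let $M_S,M_Y$ be the moduli spaces of stable $E$ and $F$. Let
$\cP\to M_S\times M_Y$ parametrize nonzero maps $\pi_*E\to F$ up to scalar.
By (A2) we have $\Ext^2(\pi_*E,F)=0$. So $\cP$ is the zero locus of a section
of a vector bundle on a projective bundle, and it inherits a virtual class
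from $[M_S]^\vir\times[M_Y]^\vir$.

Next let $\lambda$ be a numerical divisor class on $S$, and put
$B=\Pic^\lambda(S)\times S^{[n_1]}\times S^{[n_2]}$. For $(L,Z_1,Z_2)\in B$
write
\[
 N=I_{Z_1}(L),\qquad N'=I_{Z_2}(d_E-L),\qquad G=\pi_*N .
\]
Let $\widetilde W\to B$ parametrize injections $G\to F$, with $F$ torsion free
of rank $n$ and with the given numerical Chern classes. This is a space of
quotient husks, so it is proper over $B$ \cite{Ko}. Its relative tangent
complex is the cone of $\RHom(F,F)\to\RHom(G,F)$. This has amplitude $[0,1]$,
because $\Ext^2(F,F)\to\Ext^2(G,F)$ is onto. Let $W=W(\lambda,n_1,n_2)$ be the
fiber of $\det\colon\widetilde W\to\Pic(Y)$ over $d_F$. Its virtual class is
the Gysin pull-back of $[\widetilde W]^\vir$. On $W$ we set
\[
 \fe=e_u\bigl(-\RHom(N,N')\bigr)\,
 e_{-u}\bigl(\RHom(\pi_*N',F)-\RHom(N',N)\bigr).
\]
Call $\lambda$ \emph{basic} if $d_F-c_1(\pi_*L)$ is numerically equivalent to
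$D_1+\dots+D_n$ for some divisors $0\le D_i\le C$.

\subsection{Wall-crossing formula}
Let $(\cE,\cF)$ be a family with the above determinants. We twist both
sheaves formally by $(\det\cF|_y)^{-1/n}$, for a point $y\in Y$. After this
twist put
\[
 U=c_1(\det\cE|_s)\quad(s\in S),\qquad \nu=c_2(\cE).
\]
An \emph{insertion} is a polynomial $\Phi$ in $U$ and the classes
$\ch_d(\cE)^{(i)}$, $1\le i\le k$. The superscript refers to a factor of
$S^k$. On $W$ we evaluate $\Phi$ at $\cE=N\oplus N'e^u$, where $e^u$ is a
formal line bundle with first Chern class $u$.

\begin{Theorem}\label{thm:wall}
Assume \eqref{eq:star} and \textup{(A1)--(A3)}. In $\CH^*(S^k)$ we have
\[
 \int_{[\cP]^\vir}\Phi=\pm\sum_{\lambda,n_1,n_2}\Res_u
 \int_{[W(\lambda,n_1,n_2)]^\vir}\frac{\Phi}{\fe}.
\]
The sum is over basic $\lambda$ and $n_1,n_2\ge0$ with
$\lambda\cdot(d_E-\lambda)+n_1+n_2=c_2(E)$.
\end{Theorem}

The sum is finite, since $\pi_*\lambda$ takes finitely many values and
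$\Ker\pi_*$ is negative definite. For $n=1$ this is a Chow-valued form of
Mochizuki's formula \cite{Mo}. The proof is in \S\ref{sec:wall}.

\section{Applications -- Maps of higher degree}\label{sec:app}

We deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:p}. Note that
\eqref{eq:star} passes to intermediate function fields.

\subsection{Degree four}
If there is an intermediate field, apply the degree two case twice. Otherwise
the Galois group $\Gamma$ is $\mathfrak A_4$ or $\mathfrak S_4$, and we use
the construction of Recillas \cite{Re}. Let $\widetilde S$ be a smooth
equivariant model of the Galois closure. The six pairs in $\{1,2,3,4\}$ and
the three partitions into two pairs define covers $S'$ and $Y'$ of $Y$. The
map $S'\dashrightarrow Y'$ has degree two. With $V$ the standard
three-dimensional representation,
\[
 \Q[\text{points}]=\Q\oplus V,\qquad
 \Q[\text{pairs}]=\Q[\text{partitions}]\oplus V .
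\]
Holomorphic forms and zero-cycles on a resolved quotient of $\widetilde S$ are
the invariants of those on $\widetilde S$. So for both $S\dashrightarrow Y$
and $S'\dashrightarrow Y'$, equality of $p_g$ and $q$ means that $V$ does not
occur in the forms on $\widetilde S$. For both, the conclusion means that $V$
does not occur in $\CH_0(\widetilde S)$. This proves (1).

\subsection{Targets of general type}
We argue as in \cite{Be}. For minimal models, the inequalities of
Bogomolov--Miyaoka--Yau and Noether give
\[
 9\chi\ge K_S^2\ge(\deg\pi)K_Y^2\ge(\deg\pi)(2\chi-6),
 \qquad\chi=\chi(\cO_S)=\chi(\cO_Y).
\]
If $\chi\ge31$, then $\deg\pi\le4$. This proves (2).

\subsection{Finite groups}
It suffices to show that each element acts trivially on $\CH_0(S)$. By taking
successive quotients we reduce to a group $\langle\sigma\rangle$ of prime
order $\ell$. By (1) and (2), and since $p_g\ge2$, we may assume that
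$\ell\ge5$ and that $Y$ has an elliptic fibration $Y\to\Sigma$. Let
$f\subset S$ be the preimage of a general fiber.

Suppose $f$ is disconnected. Then $S$ is elliptic over a curve $\Sigma'$ on
which $\sigma$ acts nontrivially. The canonical system of $S$ comes from a
complete linear system of degree $2g(\Sigma')-2+\chi$ on $\Sigma'$. This is
very ample, which contradicts the trivial action on $H^0(K_S)$.

Suppose $f$ is a connected \'etale cover of the fiber. Then $\sigma$ acts on
$f$ by a translation of finite order, so $\sigma(z)=z$ in $\CH_0(f)$. Points
of such fibers generate $\CH_0(S)$, and we are done.

Otherwise $\sigma$ has $m\ge2$ fixed points on $f$, and $S$ is of general
type. Pass to its minimal model. The canonical bundle formula for $Y$ gives
$K_S\equiv bf+Z$ with $b\ge\chi-2$ and $Z$ effective. If $f^2>0$, then
$K_S^2\ge b^2>9\chi$. So $f^2=0$ and $K_S\cdot f=m(\ell-1)$. Now
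$K_S^2\ge bm(\ell-1)$ forces $\ell=5$ and $m=2$.

The horizontal part of $Z$ is then $4R$, where the fixed curve $R$ is smooth
and $R\cdot f=2$. Thus $K_S\cdot R\ge2b+4R^2$, and $R^2\ge-4-K_S\cdot R$ by
adjunction. Hence $5K_S\cdot R\ge2b-16$, and
\[
 K_S^2\ge8b+4K_S\cdot R\ge(48\chi-160)/5>9\chi\qquad(\chi\ge54).
\]
This contradiction proves (3).

\section{Partition function and the diagonal}\label{sec:part}

\subsection{Reduction to Hilbert schemes}
We recall three results. For $Z\in Y^{[m]}$, $Z'\in Y^{[m']}$ and a divisor
$D$, the class $R\Gamma(\cO(D))-\RHom(I_Z,I_{Z'}(D))$ has rank $m+m'$.
\begin{itemize}
\item[(CO)] Its Chern classes of degree $>m+m'$ vanish in the cohomology of
$Y^{[m]}\times Y^{[m']}$ \cite{CO}.
\item[(GT)] The virtual class of the nested Hilbert scheme
$\{I_Z\subset I_{Z'}(D)\}$ pushes forward to the cap product of its Chern
class $c_{m+m'}$ with $[Y^{[m]}\times Y^{[m']}]\times[\operatorname{Div}Y]^\vir$
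\cite{GT}. Here $\operatorname{Div}Y$ is the Hilbert scheme of curves.
\item[(CK)] We have
$[\operatorname{Div}Y]^\vir=\sum_{0\le D\le C}\mathrm{SW}(D)[D]$ for certain
numbers $\mathrm{SW}(D)$ \cite{CK}.
\end{itemize}

Fix distinct integers $w_1,\dots,w_n$ with sum zero and a variable $a$. For an
integer $m$ define $K$-classes
\begin{gather*}
 G_i=\cO(-mH)\ \ (i<n),\qquad G_n=G-\sum_{i<n}G_i,\\
 F_i=I_{Z'_i}\otimes(\det G_i)(D_i),\qquad
 C_i=R\Gamma(\cO(D_i))-\RHom(G_i,F_i),
\end{gather*}
where $Z_i'\in Y^{[m_i]}$.

\begin{Proposition}\label{prop:hilb}
If $m$ is large in terms of $\lambda,n_1,n_2$, then $\int_{[W]^\vir}\Phi/\fe$
is the value at $a=0$ of
\[
 \sum\prod_i\mathrm{SW}(D_i)
 \int_{S^{[n_1]}\times S^{[n_2]}\times\prod Y^{[m_i]}}
 \frac{\Phi}{\fe}\,
 \frac{\prod_ic_{\rk C_i}(C_i)}
 {\prod_{i\ne j}e_{(w_j-w_i)a}(\RHom(G_i-F_i,F_j))}.
\]
Here $F=\bigoplus F_ie^{w_ia}$. The sum runs over the finitely many $L$ of
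class $\lambda$, $0\le D_i\le C$ and $m_i\ge0$ for which $F$ has the given
determinant and $c_2$. It has no pole at $a=0$. In particular, the integral
vanishes unless $\lambda$ is basic.
\end{Proposition}

\begin{proof}
Consider the vector bundle $\cH=\Hom(\cO(-mH)^{n-1},G)$ over $B$. Let
$\cH^\circ$ be the open set of injections with torsion free cokernel. Its
complement has arbitrarily large codimension for $m\gg0$. Indeed, take $2l$
general ample curves. A map which drops rank along a curve does so at $l$ or
more distinct points of their union. Each point moves in one dimension and
imposes two conditions, and the conditions are independent for $m\gg0$.

So we may assume that the Chow groups and the cohomology of $B$ inject into
those of $\cH^\circ$. Push-forwards along $\widetilde W\to B$ can then be
computed over $\cH^\circ$. There $G_n$ is a flat family of torsion free
sheaves of rank one. Scaling the extension class deforms $G$ to
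$\bigoplus G_i$, and this does not change the push-forwards.

Let $\C^*$ act on $G_i$ with weight $w_i$ and localize \cite{GP}. The fixed
loci parametrize $F=\bigoplus F_i$ with $G_i\subset F_i$. They are base changes
of products of nested Hilbert schemes, and the displayed denominator is the
Euler class of the moving part. Now apply (GT) and (CK).

Since $q(S)=q(Y)$, the map $L\mapsto\det\pi_*L$ is finite \'etale on each
component of $\Pic(S)$. Thus $\det F=d_F$ cuts out finitely many reduced
points $L$. At these points the twist by $(\det F|_y)^{-1/n}$ is trivial,
because $\sum w_i=0$.
\end{proof}

\subsection{Graphs}\label{subsec:graphs}
Let $\mathcal Z\subset X^{[m]}\times X$ be the universal subscheme, and put
$\theta=q\,\partial/\partial q$.

\begin{Lemma}\label{lem:wick}
There are series $f_{d_1,\dots,d_l}\in\Q[c_1,c_2][[q]]$ such that for every,
possibly disconnected, surface $X$ we have in $\CH^*(X^l)[[q]]$
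\[
 \sum_mq^m\int_{X^{[m]}}\prod_{i=1}^l\ch_{d_i}(\cO_{\mathcal Z})^{(i)}
 =\sum_{\Pi}\prod_{b\in\Pi}\Delta_{b*}f_{(d_i)_{i\in b}} .
\]
Here $\Pi$ runs over set partitions of $\{1,\dots,l\}$, and $\Delta_b$ is the
small diagonal of the factors in $b$. Moreover
$f_{d_1,\dots,d_l,2}=\theta f_{d_1,\dots,d_l}$ for $l\ge1$.
\end{Lemma}

\begin{proof}
The recursion of \cite[\S3]{EGL} is valid in Chow groups. It writes the left
side as a universal sum of products of diagonals, decorated by monomials in
$c_1,c_2$. The coefficients are polynomials in the Chern numbers of $X$. The
same then holds for the cumulants of the left sides.

The left side is multiplicative under disjoint unions, and equals $1$ for
$l=0$. So a cumulant vanishes when its points lie in more than one component,
and is unchanged when a component is added to $X$.

Suppose a partition with several blocks occurs in a cumulant. Take a finest
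one, and place its blocks on different components. No linear relation among
$1,c_1,c_1^2,c_2$ holds in the cohomology of all surfaces, and the Chern
numbers of $X$ can be varied by adding further components. This gives a
contradiction. In the same way, the coefficients of the small diagonal do not
depend on the Chern numbers. The last assertion follows by integrating
$\ch_2(\cO_{\mathcal Z})=[\mathcal Z]$ over its factor $X$.
\end{proof}

Apply Grothendieck--Riemann--Roch to the integrand of
Proposition~\ref{prop:hilb}, and Lemma~\ref{lem:wick} to each Hilbert scheme.
The result is a sum over graphs. The vertices are copies of $S$ and $Y$, and
the edges are $\Delta_S$, $\Delta_Y$ and the graph of $\pi$. Contract a
spanning forest, starting with the edges $\Delta_S$. By the self-intersection
formula, each remaining edge contributes $c_2(S)$ or $c_2(Y)$.

This leads to the following notion. Let $\Xi$ be a set of divisor classes on
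$S$. Take maps of finite sets $\{1,\dots,k\}\to I\to J$, and let
$Z=S^I\times_{Y^I}Y^J$. Cap $[Z]$ with a class $\gamma\in\CH^*(Y^J)$ and, on
each factor $S$, with a monomial in $\Xi$ and $c_2(S)$. Push the result to
$S^k$. We call such a class \emph{$\Xi$-elementary}. The integrals in
Proposition~\ref{prop:hilb} are linear combinations of
$\{L,d_E,K_S\}$-elementary classes.

\begin{Lemma}\label{lem:project}
Let $n\ge2$, and let $\Gamma\in\CH^k(S^k)$ be $\Xi$-elementary. Up to the
kernel of $\varpi^{\otimes k}$, it is a multiple of an external product of
diagonals in disjoint pairs of factors and of divisors from $\Xi$ in the other
factors.
\end{Lemma}

\begin{proof}
The elements of $J$ not hit by $\{1,\dots,k\}$ can be integrated into
$\gamma$. Then $\Gamma=\gamma\cap\prod_j\zeta_j$. Here $\zeta_j$ is a cycle of
dimension $d_j\le2$ on the $l_j$-fold fiber power of $S$ over $Y$, and
$\sum l_j=k$.

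If $(l_j,d_j)=(1,2)$, then $\Gamma$ is pulled back from $Y$ in that factor,
so $\varpi$ kills it. Otherwise $d_j\le l_j$ for all $j$. Since $\Gamma$ has
dimension $k$, it vanishes unless $d_j=l_j$ for all $j$, and then only the
degree zero part of $\gamma$ contributes. For $l_j=2$, $\zeta_j$ is a multiple
of $\Delta_S$ or $[S\times_YS]$. For $l_j=1$, it is a multiple of $\xi$ or
$\pi^*\pi_*\xi$ with $\xi\in\Xi$. In each case $\varpi$ kills the second
alternative.
\end{proof}

Let $X$ be a variable and $x\in\Lambda$. In Lemma~\ref{lem:project}, replace
each diagonal by $X$ and each divisor $\xi$ by $\xi\cdot x$. This attaches a
polynomial $\langle\Gamma\rangle(X,x)$ to every formal linear combination
$\Gamma$ of elementary classes of codimension $k$. Its value at $X=x^2$ is
$\int_{S^k}\Gamma\cdot x^{\times k}$.

\begin{Lemma}\label{lem:formal}
Suppose $p\ne0$. If $\Gamma$ vanishes in $\CH^k(S^k)$, then
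$\langle\Gamma\rangle(X,x)=0$ identically.
\end{Lemma}

\begin{proof}
Let $p_i\in\CH^{2i}(S^{2i})$ be the sum, over all perfect matchings, of the
product of $i$ copies of $p$. Restrict two factors to the diagonal and
integrate them out. This sends $p_i$ to $(\deg(p\cdot\Delta_S)+2i-2)p_{i-1}$.
As $p$ is homologically trivial, the coefficient is $2i-2$. Hence $p_i\neq0$
for all $i\ge1$.

Symmetrize $\Gamma$, apply $p$ to the first $2i$ factors, and pair the others
with $x$. Since $p$ kills divisors, only terms in which the first $2i$ factors
are matched among themselves survive. The result is a nonzero constant times
$(\partial_X^i\langle\Gamma\rangle)(x^2,x)\,p_i$. So all these derivatives
vanish.
\end{proof}

\subsection{Partition function}
Let $n\ge2$, and assume that $d_E$ is orthogonal to $\Lambda$. The class $K_S$
and all classes pulled back from $Y$ are also orthogonal to $\Lambda$. For
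$x\in\Lambda$ define
\[
 Z_\lambda(x)=\sum q_E^{c_2(E)}q_F^{c_2(F)}
 \int_{[W(\lambda,n_1,n_2)]^\vir}\frac{\exp(\nu/x)}{\fe}.
\]
The sum is over $n_1,n_2,c_2(F)$, with
$c_2(E)=\lambda\cdot(d_E-\lambda)+n_1+n_2$. Give $u,q_E,q_F$ the degrees
$1,4-n,0$. By Riemann--Roch,
\[
 \chi(\pi_*E,F)-\chi(E,E)-\chi(F,F)=(4-n)c_2(E)+\text{const}.
\]
So $Z_\lambda(0)$ is homogeneous, of a degree independent of $\lambda$.

We compare with a \emph{model}, in which $Y^\circ$ is a $K3$ surface,
$S^\circ$ is the disjoint union of $n$ copies of it, $d_E=0$ and
$d_F=\det\pi_*L^\circ$. The definition of $W$ and Proposition~\ref{prop:hilb}
still apply. We get a series $Z^\circ(x^\circ)$ for
$x^\circ\in H^2(S^\circ,\C)$ with $\pi_*x^\circ=0$.

In the model, the trace $\Ext^2(F,F)\to H^2(\cO)$ gives a cosection on $W$. By
Serre duality it is surjective unless $\mathrm{id}_F$ factors through $G$. So
only $F=G$ contributes, and
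\begin{equation}\label{eq:model}
 Z^\circ(x^\circ)=(\text{a monomial})\sum q_E^{n_1+n_2}q_F^{n_1}
 \int_{(S^\circ)^{[n_1]}\times(S^\circ)^{[n_2]}}
 \frac{\exp(\nu/x^\circ)}{\fe}\bigg|_{F=\pi_*N}.
\end{equation}

\begin{Proposition}\label{prop:exp}
There are $T,h\in\Q[u^{\pm1}][[q_E,q_F]]$, depending only on $n$ and
homogeneous of degrees $2$ and $1$, such that $h=u+O(q_E)$ and
\[
 Z_\lambda(x)=Z_\lambda(0)\exp\bigl(\tfrac12Tx^2+h\,\lambda\cdot x\bigr).
\]
The same formula holds in the model.
\end{Proposition}

\begin{proof}
In Proposition~\ref{prop:hilb} replace $c_{\rk C_i}(C_i)$ by
$e_\varepsilon(C_i)$ and keep $a$ as a variable. Call the resulting series
$\widetilde Z_\lambda(x)$. We have
\[
 e_w(V)=w^{\rk V}\exp\sum_{j\ge1}(-1)^{j-1}(j-1)!\,\ch_j(V)w^{-j},
\]
and the ranks are linear in $n_1,n_2,m_i$ with universal slopes. Hence, for
fixed $L$ and $D_i$, the graph sum of \S\ref{subsec:graphs} is a monomial times
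the exponential of the sum over connected graphs.

A connected graph is an integral over a two-dimensional fiber power of $S$
over $Y$. So it contains $x$ at most twice. If it contains $x$ twice, it has no
other class of positive degree. As $\pi_*x=0$, it is then a universal multiple
of $x^2$. If it contains $x$ once, it has exactly one other divisor class. By
orthogonality it is then a universal multiple of $\lambda\cdot x$.

Choose $L^\circ,x^\circ$ with $(x^\circ)^2=x^2$ and
$L^\circ\cdot x^\circ=\lambda\cdot x$. We obtain
\[
 \widetilde Z_\lambda(x)\,\widetilde Z^\circ(0)
 =\widetilde Z_\lambda(0)\,\widetilde Z^\circ(x^\circ).
\]
Fix an order in $q_E$, and take $m$ large enough for that order. Up to this
order the four series have no pole at $\varepsilon=0$, by (CO) applied on
$\cH^\circ$. After setting $\varepsilon=0$ they have no pole at $a=0$. Hence
the identity holds without the tildes.

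The series $Z^\circ(0)$ is invertible by \eqref{eq:model}. The same graph
argument, applied directly to \eqref{eq:model}, shows that
$Z^\circ(x^\circ)/Z^\circ(0)$ has the stated form. For $n_1=n_2=0$ we have
$\nu/x^\circ=u\,L^\circ\cdot x^\circ$, which gives the leading term of $h$.
\end{proof}

\subsection{The contact term}

\begin{Proposition}\label{prop:T}
For $n=2,3$, some negative power of $u$ occurs in $T$.
\end{Proposition}

\begin{proof}
We compute the coefficient $T_1$ of $q_F$ from \eqref{eq:model}. Take
$L^\circ=0$ and $x^\circ=(x_1,\dots,x_n)$ with $\sum x_j=0$. Let $I_j$ be the
restriction of $N'$ to the $j$-th sheet. Let $q=\pm q_E$ absorb the signs
arising from Serre duality.

For $n_1=0$ the sheets decouple, and the $j$-th one has the weight
$e_u(R\Gamma(I_j))^{2-n}$. If $n_1=1$ and $Z_1$ is a point $z$ on the $i$-th
sheet, then $1/\fe$ acquires the factor
\[
 \pm y_i^{-2}\prod_jy_j,\qquad y_j=e_u(I_j|_z).
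\]
Let $\langle y_j^r\rangle\in H^*(Y^\circ)[u^{\pm1}][[q]]$ be the normalized
expectation on the $j$-th sheet, with $\exp(\nu/x^\circ)$ included in the
weight. Let $\cY(q)$ be the component of $\langle y_j\rangle$ in $H^0$.

Since $\log y_j$ is linear in $\ch(\cO_{\mathcal Z})$, trees attached to $z$
exponentiate. By the last assertion of Lemma~\ref{lem:wick}, the effect of
$x_j$ on them is $q\mapsto qe^{x_j}$. A graph with a loop contains
$c_2(Y^\circ)$. Therefore $\langle y_j^r\rangle=\cY(qe^{x_j})^r$, up to a
multiple of $c_2(Y^\circ)$ which is independent of $x_j$.

Put $\phi=q\cY^{-2}$. Up to sign and an additive constant, the coefficient of
$q_F$ in $\log Z^\circ(x^\circ)$ is
$\int_{Y^\circ}\sum_i\phi(qe^{x_i})\prod_j\cY(qe^{x_j})$. Using
$\sum x_j=0$, we get
\[
 \pm T_1=\cY^n\bigl(\theta^2\phi+n\phi\,\theta^2\log\cY\bigr).
\]
The Hilbert scheme of one point gives $\cY=u+qu^{n-3}+O(q^2)$. For $n=2$ this
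yields
\[
 \pm T_1=q-4q^2u^{-2}+O(q^3).
\]
For $n=3$, the weight multiplied by $y_j$ is $e_u(-\RHom(I_z,I_j))$. By (CO),
this class and the weight itself are both $u^{-2}$ times polynomials in $u$.
So $\cY$ contains no negative power of $u$, and $\cY=u+q$ by homogeneity.
Hence
\[
 \pm T_1=\frac{q(u^2-uq+q^2)}{u+q}=uq-2q^2+3q^3u^{-1}+O(q^4).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:p}}
Suppose that $p\ne0$.

\subsubsection{Choice of determinants}
Let $H_1$ be ample on $Y$. Take an odd $r$ so large that $A=2H_1-re_0$ is not
pseudo-effective. Then take $H=H_0-e_0-e_1-e_2$, where $H_0$ is pulled back
from the blow-down and is so positive that $H$ is ample and $A\cdot H>0$. The
number $A\cdot H$ is odd. If $0<D\le C$, then $D\cdot e_0\le0$, so
$A\cdot D>0$. Put
\[
 d_F=\det\pi_*\cO(je_0'),\qquad d_E=-s\,\pi^*A+t\,e_0'.
\]
Choose $j$ so that $d_F\cdot H$ is prime to $n$. Choose $t>c_0$ with
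$t\equiv n+1\pmod2$. Then (A1)--(A3) hold for all large odd $s$, and $d_E$ is
orthogonal to $\Lambda$.

A divisor on $S$ defines an element of the plane $\Lambda^\vee$. Choose a
nonzero homogeneous polynomial $R\ge0$ on $\Lambda^\vee$, of positive degree,
which vanishes at the finitely many divisors
$0\le D\le\operatorname{div}\pi^*\eta$. Set
\[
 \fB=h^{\deg R}\sum_{\lambda\text{ basic}}R(\lambda)Z_\lambda(0).
\]

\subsubsection{The series $\fB T^i$ contains no negative power of $u$}
Apply Theorem~\ref{thm:wall} to $\Phi=U^b\nu^{(1)}\cdots\nu^{(k)}$, and take
the part of codimension $k$.

On the left, push forward to $M_S\times M_Y$. This introduces Chern classes of
$-\RHom(\pi_*\cE,\cF)$. Use Grothendieck--Riemann--Roch and integrate over
$[M_Y]^\vir$. We obtain integrals over $[M_S]^\vir$ of polynomials in the
normalized classes $\ch(\cE)^{(i)}$, $1\le i\le k+l$. The last $l$ factors are
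then integrated against Chern classes of $S$ and a class pulled back from
$Y^l$.

Evaluate these integrals by Theorem~\ref{thm:wall} for $\mathrm{id}_S$, with
the form $\pi^*\eta$, with $c_2(F)=0$, and with $d_F$ a very large multiple of
$\pi^*H$. In that case $\cP$ is a projective bundle over $M_S$, and inserting a
power of $U$ recovers a nonzero multiple of $[M_S]^\vir$. By
Proposition~\ref{prop:hilb} and \S\ref{subsec:graphs}, our left side is
therefore a combination of $\{D,d_E,K_S\}$-elementary classes, where
$0\le D\le\operatorname{div}\pi^*\eta$. The polynomial attached to such a class
depends only on $X$ and $D\cdot x$. So it is killed by the operator
$R(\partial_x)|_{x=0}$.

On the right, the polynomial attached to the terms of class $\lambda$ depends
only on $X$ and $\lambda\cdot x$. If $\lambda$ vanishes on $\Lambda$, it is
killed as well. Otherwise $x^2$ and $\lambda\cdot x$ are algebraically
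independent on $\Lambda$, so the polynomial is determined by its value at
$X=x^2$. By Proposition~\ref{prop:exp}, it is the appropriate coefficient of
\[
 \Res_u\,u^bZ_\lambda(0)\exp\bigl(\tfrac12TX+h\,\lambda\cdot x\bigr).
\]
By Lemma~\ref{lem:formal} the two sides have the same polynomial. Applying
$R(\partial_x)|_{x=0}$ gives $\Res_uu^b\fB T^i=0$ for all $b,i\ge0$.

\subsubsection{The series $\fB$ is zero}
Up to powers of $u$, both $\fB$ and $T$ are Laurent series in $q_E/u^{4-n}$
over the field $\Q((q_F))$. Write $T=T_++T_-$, where $T_-$ collects the
negative powers of $u$. By the previous step, $\fB T_-^i=\fB(T-T_+)^i$
contains no negative power of $u$. But $T_-\ne0$ by
Proposition~\ref{prop:T}. If $\fB\ne0$, the leading term of $\fB T_-^i$ has
negative degree in $u$ for large $i$. Hence $\fB=0$.

\subsubsection{The series $\fB$ is nonzero for large $s$}
For basic $\lambda$ put $D_\lambda=d_F-c_1(\pi_*L)$, as a numerical class. The
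order of $Z_\lambda(0)$ in $q_E$ is at least
\[
 \lambda\cdot(d_E-\lambda)=\text{const}+s\,A\cdot D_\lambda
 +(t\,\lambda\cdot e_0'-\lambda^2),
\]
with a constant independent of $\lambda$. The last bracket is bounded below
and independent of $s$. Also $A\cdot D_\lambda\ge1$ unless $D_\lambda=0$. Some
$\lambda\in je_0'+\mathbb Zv_1+\mathbb Zv_2$ has $R(\lambda)>0$, and it is the
class of an $L$ with $\det\pi_*L=d_F$.

Consider the $\lambda$ with $R(\lambda)>0$ for which some $W$ is nonempty. For
$s\gg0$, the minimum of $\lambda\cdot(d_E-\lambda)$ over them is attained only
where $D_\lambda=0$. At this order $n_1=n_2=0$, and $W$ consists of the reduced
points $F=\pi_*L$.

Fix also the power of $q_F$. Up to a common factor, such a point contributes
$(-1)^{\chi(L,d_E-L)}R(L)$. Since $(d_E-2L)^2$ is determined by $c_2(E)$, the
sign is $(-1)^{L\cdot K_S}$ up to a constant.

If $n=2$, then $K_S$ is numerically a pull-back, so $L\cdot K_S$ is constant.
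If $n=3$, note that $c_2(E)$ and $c_2(F)$ determine $L\cdot d_E-L^2$ and
$L^2-L\cdot K_S$. Hence $L\cdot K_S=t\,L\cdot e_0'+\text{const}$, and $t$ is
even. In both cases all signs agree, so $\fB\ne0$. This contradiction proves
Theorem~\ref{thm:p}.\qed

\section{Quiver description}\label{sec:quiver}

\subsection{Triples}
A \emph{triple} consists of coherent sheaves $E$ on $S$ and $F$ on $Y$ and a
map $a\colon\pi_*E\to F$. We write $\tilde a\colon E\to\pi^!F$ for the adjoint
map. The \emph{type} is $(\rk E,\rk F)$. Over the geometric generic point of
$Y$, a triple is a representation $a_k\colon E_k\to F$ $(1\le k\le n)$ of the
star quiver, and the Galois group permutes the arms transitively.

For a rational polynomial $\delta$ of degree at most one and a triple of type
$(i,j)$, put
\[
 p_\delta(m)=\frac{\chi(\pi_*E(mH))+\chi(F(mH))+ni\,\delta(m)}{ni+j}.
\]
A torsion free triple is \emph{$\delta$-semistable} if no nonzero subtriple has
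larger $p_\delta$. From now on $E,F$ have the invariants of
\S\ref{subsec:moduli}. Let $\delta_0$ be the value at which $(E,0)$ and
$(0,F)$ have the same $p_\delta$. We take $\delta>\delta_0$, so that $a\ne0$
for semistable triples.

Record the $\cO_S$-structure as a twisted loop at $\pi_*E$. Then triples are
quiver sheaves with relations on $Y$, and the stability above is that of
Schmitt \cite{Sc}. He constructs the moduli space as a GIT quotient, projective
over the affine space of traces along oriented cycles. These traces are
constant here. So the stack $M^\delta$ of semistable triples with fixed
determinants, taken modulo scalars, has a projective good moduli space. By
(A1), $M^\delta=\cP$ for $\delta$ slightly larger than $\delta_0$.

\subsection{Slope estimates}\label{subsec:slope}
Write $x\lesssim y$ if $x-y$ is bounded above in terms of $\pi$ and $H$ only.
Pull-back by $\pi$ preserves slope semistability. By adjunction,
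$\mu_{\max}(\pi_*E)\lesssim\mu_{\max}(E)$. For $N$ of rank one it follows that
\begin{equation}\label{eq:rankone}
 \mu(N)\lesssim\mu_{\min}(\pi_*N)\le\mu_{\max}(\pi_*N)\lesssim\mu(N).
\end{equation}

Shift all slopes so that $\mu(F)=0$ and $\mu(E)=-g$. Write the coefficient of
$m$ in $\delta$ as $g+3\tau$, so that $\tau\ge0$. A subtriple $(E',F')$ of type
$(i,j)$ in a semistable triple satisfies
\begin{equation}\label{eq:stab}
 ni\,(\mu(E')+g+\tau)+j\,(\mu(F')-2\tau)\le0,
\end{equation}
and a quotient satisfies the reverse inequality. Let $F_a$ be the saturated
image of $a$. We get
\begin{equation}\label{eq:cons}
 \mu_{\min}(F)\ge-4\tau,\quad\mu_{\max}(E)\le\tau-g,\quad
 \mu_{\min}(F/F_a)\ge2\tau .
\end{equation}
In particular $\mu(F_a)\le0$, and $\mu(F_a)\le-\tau$ if $F_a\ne F$.

\begin{Lemma}\label{lem:line}
If $\tilde a$ is injective, then $n=3$ and the three planes $a_k(E_k)$ have a
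common line.
\end{Lemma}

\begin{proof}
Clearly $n\ge2$. If $n=2$, then $\pi^*d_F+2\omega-d_E$ is effective. If $n=3$
and there is no common line, then $\wedge^2\tilde a$ induces, outside a finite
set, an injection $\pi_*\cO(d_E-\omega)\to\wedge^2F$. Its determinant shows
that $2d_F+\frac32\pi_*\omega-\pi_*d_E$ is effective. Since $\omega$ is
effective, both cases contradict (A3).
\end{proof}

So a semistable triple is of one of three kinds.
\begin{itemize}
\item[(I)] $N'=\Ker\tilde a$ has rank one. Put $N=E/N'$. By \eqref{eq:stab}
and \eqref{eq:rankone},
\[
 \mu(N')\le-g-\tau,\qquad \tau-g\le\mu(N)\lesssim\mu(F_a)\le0.
\]
\item[(II)] $\tilde a$ is injective and the three planes coincide. Then
$-g\lesssim\mu(F_a)\le-\tau$.
\item[(III)] $\tilde a$ is injective and the planes are distinct. Their common
line gives a saturated subtriple $(N',F')$ of type $(1,1)$. In the quotient
$(N,F'')$, the map $\pi_*N\to F''$ is generically onto. By \eqref{eq:stab},
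\begin{equation}\label{eq:III}
 \tau\le3(\mu(N)+g)+2\mu(F'').
\end{equation}
Moreover $\mu(N)\lesssim\mu(F'')$ and
$-2g-\mu(N)=\mu(N')\lesssim\mu(F')=-2\mu(F'')$. Hence
$\mu(N)\lesssim\mu(F'')\lesssim2g$.
\end{itemize}
In each case $\tau$ is bounded. So $M^\delta$ is empty for large $\delta$, and
by \eqref{eq:cons} the triples that are semistable for some $\delta$ form a
bounded family.

A strictly semistable triple has a Jordan--H\"older factor with $ni\ne2j$.
Otherwise $n=2$ and there are two stable factors of type $(1,1)$, contrary to
Lemma~\ref{lem:line}. Such a factor determines $\delta$. Hence strictly
semistable triples exist for only finitely many $\delta$, which we call
\emph{critical}.

\subsection{Tangent complex}
We give $M^\delta$ the derived structure of \cite{TV}, and fix the determinants
by the derived determinant maps \cite{STV}. The deformation complex of a triple
is the cone of
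\[
 \RHom(E,E)\oplus\RHom(F,F)\to\RHom(\pi_*E,F).
\]
After fixing determinants, the cohomology of the tangent complex in degree two
is the cokernel of
\[
 \Ext^2(E,E)\oplus\Ext^2(F,F)\to
 \Ext^2(\pi_*E,F)\oplus H^2(\cO_S)\oplus H^2(\cO_Y).
\]
By Serre duality and \eqref{eq:star}, its dual consists of the maps
$\psi\colon F\to\pi_*E(K_Y)$ and forms $\eta_1,\eta_2\in H^0(K_Y)$ which
satisfy, at the generic point,
\begin{equation}\label{eq:psi}
 \psi_ka_k=\eta_1\,\mathrm{id}_{E_k}\quad(1\le k\le n),\qquad
 \sum_ka_k\psi_k=\eta_2\,\mathrm{id}_F .
\end{equation}
These equations make sense for a triple of any type $(i,j)$. They pass to
direct summands of the generic fiber, and taking traces gives
\begin{equation}\label{eq:trace}
 ni\,\eta_1=j\,\eta_2 .
\end{equation}

\begin{Proposition}\label{prop:qs}
For a triple in $M^\delta$, the equations \eqref{eq:psi} have only the zero
solution. Thus $M^\delta$ is quasi-smooth for every $\delta>\delta_0$.
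\end{Proposition}

\begin{proof}
We have $\eta_2=2\eta_1$. If $\eta_1\ne0$, then $\tilde a$ is injective. The
common line of Lemma~\ref{lem:line} splits off from the generic fiber as a
summand of type $(1,1)$. This gives $\eta_2=3\eta_1$, a contradiction. So
$\eta_1=\eta_2=0$.

If $\tau\lesssim0$, then $\psi=0$ by \eqref{eq:cons} and (A2). We may therefore
assume that $\tau$ exceeds all the implied constants below.

We need one remark. Consider \eqref{eq:psi} with $\eta_1=\eta_2=0$ for a triple
of type $(1,j)$ with $a\ne0$. Then $\psi$ vanishes on the image of $a$. To see
this, regard $a_k$ as a vector and $\psi_k$ as a covector. We have
$\psi_k(a_k)=0$ and $\sum a_k\otimes\psi_k=0$. The claim is clear if the $a_k$
are independent or all proportional. Otherwise $n=3$ and the $a_k$ satisfy a
single relation, with nonzero coefficients. The $\psi_k$ are then nonzero
multiples of one covector, which kills every $a_k$.

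In case (I), apply the remark to the quotient $(N,F)$. The composite
$F\to\pi_*N(K_Y)$ factors through $F/F_a$. It vanishes by \eqref{eq:cons},
since $\mu(N)\lesssim0$. So $\psi$ takes values in $\pi_*N'(K_Y)$. The map
$\psi a\colon\pi_*N\to\pi_*N'(K_Y)$ vanishes because
$\mu(N)-\mu(N')\ge2\tau$. Thus $\psi$ factors through $F/F_a$, and it is zero
by \eqref{eq:cons}.

In case (II), each $\psi_k$ kills the common plane. Again $\psi$ factors
through $F/F_a$ and is zero.

In case (III), $\psi$ kills $F'$. By the remark applied to $(N,F'')$, it is a
map $F''\to\pi_*N'(K_Y)$. Suppose it is nonzero. The kernels of the $\psi_k$
are then three distinct lines, so it is injective. Hence
\[
 \mu(N)\lesssim\mu(F'')\lesssim\mu(N')=-2g-\mu(N).
\]
Now \eqref{eq:III} gives $\tau\lesssim\mu(N)-g\lesssim-2g$, which contradicts
(A2).
\end{proof}

\subsection{Degenerate triples}
Call a torsion free triple of type $(i,j)$ with $i,j\ge1$ \emph{degenerate} if
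\eqref{eq:psi} has a solution with $(\eta_1,\eta_2)\ne0$. Both forms are then
nonzero by \eqref{eq:trace}. So $\tilde a$ and $\psi$ are injective, $a$ is
generically onto, and $i\le j$.

\begin{Lemma}\label{lem:deg}
Let $(E',F')$ be a degenerate proper direct summand of a triple in $M^\delta$.
If it has type $(1,n)$, then $|\mu(E')-\mu(F')|\lesssim0$. Otherwise
$|c_1(E')\cdot v_0|\lesssim0$.
\end{Lemma}

\begin{proof}
For any type $(1,j)$ we have $|\mu(E')-\mu(F')|\lesssim0$ by
\eqref{eq:rankone}. This proves the first claim. The other possible types are
$(i,i)$, and $(1,2)$ when $n=3$.

For type $(i,i)$, the divisor of $\det\tilde a$ is contained in
$i\operatorname{div}\pi^*\eta_1$. For type $(1,2)$, the rank one sheaf
$M=\Ker a$ has $\mu(E')\lesssim\mu(M)$. So the nonzero map $\pi^*M\to E'$
vanishes on a divisor of bounded degree.

In both cases $c_1(E')$ differs from a class orthogonal to $v_0$ by an
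effective divisor of bounded degree. Such divisors lie in finitely many
numerical classes.
\end{proof}

\section{Wall-crossing formula}\label{sec:wall}

\subsection{Enhanced master spaces}
Let $\delta$ be critical, with neighboring parameters
$\delta_-<\delta<\delta_+$. The stacks $M^{\delta_\pm}$ are the semistable loci
in $M^\delta$, relative to its good moduli space, for a determinant line bundle
$\mathcal L$ and its inverse. The weight of $\mathcal L$ on a summand of type
$(i,j)$ is proportional to $ni-2j$.

Stabilizers in $M^\delta$ can be large. Following \cite[Ch.~4]{Mo} and
\cite[\S5]{NY}, we add a full flag in the vector space
$H^0(\pi_*E(mH))\oplus H^0(F(mH))$, where $m\gg0$. Let $\ell$ be its dimension,
and let $\Theta$ be the relative tangent bundle of the flag bundle. Linearize
by $\mathcal L^\vartheta$, $\vartheta\in\Q$, times a generic relatively ample
line bundle. For $\pm\vartheta\gg0$ the quotients are the flag bundles over
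$M^{\delta_\pm}$.

A decomposition of a flagged object gives a partition of $\{1,\dots,\ell\}$.
For a polystable object the summands have equal slopes. With three summands
this would impose two independent linear conditions on $\vartheta$ and the
weights, which is excluded by genericity. So there are finitely many walls in
$\vartheta$. At each of them, a strictly polystable object has two stable
summands and stabilizer $\C^*$.

The master space \cite{Th} for such a wall is therefore a proper
Deligne--Mumford stack. It is smooth over $M^\delta$, so it has an equivariant
perfect obstruction theory by Proposition~\ref{prop:qs}. Apply virtual
localization \cite{GP} on its product with $S^k$ to the class
$\Phi\,e(\Theta)/\ell!$. Take residues and add over the walls, as in
\cite[\S6]{NY}. We obtain
\begin{equation}\label{eq:master}
 \int_{[M^{\delta_+}]^\vir}\Phi-\int_{[M^{\delta_-}]^\vir}\Phi
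 =\pm\sum_Z\Res_u\int_{[Z]^\vir}\frac{\Phi\,e(\Theta)}{\ell!\,e(N_Z^\vir)}.
\end{equation}
Here $Z$ parametrizes pairs of stable flagged summands with given numerical
invariants and given total determinants. The variable $u$ is the weight of the
summand with $ni>2j$, and the sign is universal.

\subsection{Vanishing of fixed loci}

\begin{Lemma}\label{lem:vanish}
We have $[Z]^\vir=0$, unless the summands are $(N',0)$ and $(N,F)$, of types
$(1,0)$ and $(1,n)$, with $|\mu(N)|\lesssim0$.
\end{Lemma}

\begin{proof}
Suppose $Z$ is not of this form. We claim that at every point of $Z$ some
summand has $i,j\ge1$ and is not degenerate. For the types $(1,0),(1,n)$ this
is Lemma~\ref{lem:deg}. The types $(2,0),(0,n)$ do not occur, since $a\neq0$.
In the remaining cases $n\ge2$, and every summand with $i\ge1$ has $j\ge1$ and
is not of type $(1,n)$. If all these were degenerate, Lemma~\ref{lem:deg} would
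give $|d_E\cdot v_0|\lesssim0$, contrary to (A3).

Choose numbers $b_1,b_2$ with $ni\,b_1\ne j\,b_2$ for the types $(i,j)$ of both
summands. The determinants of the two sheaves in the first summand give maps
from the obstruction sheaf of $Z$ to $H^2(\cO_S)$ and $H^2(\cO_Y)$. Pair them
with $b_1\pi^*\eta$ and $b_2\eta$, with the sign convention of \eqref{eq:psi},
to obtain a cosection.

Suppose it vanishes at a point. By Serre duality there are
$\zeta_1,\zeta_2\in H^0(K_Y)$ such that \eqref{eq:psi} is solvable on the
first summand with the forms $(\zeta_1+b_1\eta,\zeta_2+b_2\eta)$, and on the
second with $(\zeta_1,\zeta_2)$. By the claim one of these pairs is zero. The
other is then $\pm(b_1\eta,b_2\eta)$, which violates \eqref{eq:trace}. So the
cosection is surjective.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:wall}}
Enlarge the bound in Lemma~\ref{lem:vanish} so that it includes all basic
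classes, and consider the remaining $Z$. Equality holds in \eqref{eq:stab} for
$(N',0)$. Hence $\tau=g+\mu(N)$, which is large by (A2).

If $(N,F)$ is $\delta$-semistable, then $F_a=F$. Otherwise we would have
$\mu(N)\lesssim\mu(F_a)\le-\tau$. So $\pi_*N\to F$ is injective.

Conversely, let $\pi_*N\to F$ be injective with $F$ torsion free. Then
$\mu_{\max}(F)\lesssim0$ by \eqref{eq:rankone}, so subtriples $(0,F')$ satisfy
\eqref{eq:stab} strictly. Every other nonzero subtriple has full rank. So
$(N,F)$ is $\delta$-stable.

Thus $Z$ is a product of two flag bundles over $W(\lambda,n_1,n_2)$, where
$\lambda=c_1(N)$. The $K$-class of the fixed part of the tangent complex, with
the flags omitted, is
\[
 T_{S^{[n_1]}}+T_{S^{[n_2]}}+\RHom(\pi_*N,F)-\RHom(F,F)
 +R\Gamma(\cO_Y)-R\Gamma(\cO_S).
\]
The last two terms cancel by \eqref{eq:star}. Therefore $[Z]^\vir$ is the
pull-back of $[W]^\vir$. The Euler class of the moving part is $\fe$ times that
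of the moving part of $\Theta$, and the latter cancels in \eqref{eq:master}.

Let $\ell'$ and $\ell-\ell'$ be the dimensions of the vector spaces attached to
the two summands. Integration over the flags leaves
\[
 \frac{\ell'!\,(\ell-\ell')!}{\ell!}\,\Res_u\int_{[W]^\vir}\frac\Phi\fe .
\]
Both summands are $\delta$-stable, and $ni\neq2j$ for them. So each of the
$\binom\ell{\ell'}$ partitions of $\{1,\dots,\ell\}$ occurs for exactly one
$\vartheta$. The contributions add up to $\Res_u\int_{[W]^\vir}\Phi/\fe$.

Each $(\lambda,n_1,n_2)$ in our range with $W\neq\emptyset$ occurs for exactly
one critical $\delta$. By Proposition~\ref{prop:hilb}, only basic $\lambda$
contribute. Finally, add \eqref{eq:master} over all critical values. The first
moduli space is $\cP$, with the virtual class of \S\ref{subsec:moduli} by
\cite{Si}, and the last is empty by \S\ref{subsec:slope}. This proves
Theorem~\ref{thm:wall}.\qed

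\end{document}
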